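\documentclass[11pt]{amsart}
\usepackage[text={155mm,235mm},centering]{geometry}
\usepackage{amssymb,mathtools,enumitem,tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newenvironment{enumeratea}{\begin{enumerate}[label=(\alph*)]}{\end{enumerate}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\fk}[1]{\mathfrak{#1}}
\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hol}{Hol}
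\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{Riemannian foliations and the Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C12; 19K56; 22A22}
\keywords{Riemannian foliation, Molino theory, Novikov conjecture, Baum--Connes conjecture}

\begin{abstract}
By a theorem of Tu, the Baum--Connes assembly map of a foliation is bijective when the holonomy groupoid is Hausdorff and amenable. Many Riemannian foliations are not amenable. We prove that every Riemannian foliation of a closed manifold satisfies the strong Novikov conjecture: the assembly map of its holonomy groupoid is split injective, with arbitrary coefficients. We do so by identifying this map with an assembly map of a finitely generated linear group. We also prove that it is bijective in codimension at most three, and that the monodromy groupoid inherits both conjectures from the fundamental group of the ambient manifold.
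\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A leafwise elliptic operator on a closed foliated manifold $(M,\cl F)$ usually has no numerical index, because the leaves need not be compact. Its index lies instead in the $K$-theory of the reduced $C^*$-algebra of the holonomy groupoid $\Hol(\cl F)$. For the foliation of a torus by lines of irrational slope, for instance, this algebra is a stabilized irrational rotation algebra. Baum and Connes \cite{BC00} organized all such indices into an assembly map, which for a groupoid $\cl G$ and a coefficient algebra $A$ takes the form
\begin{equation*}
  \mu_{\cl G,A}:\Ktop_*(\cl G;A)\to K_*(A\rtimes_r\cl G).
\end{equation*}
The Baum--Connes conjecture for $\cl F$ asserts that the assembly map of $\Hol(\cl F)$ is bijective, and the strong Novikov conjecture asserts that it is injective. Injectivity is the part that implies the invariance of higher signatures under leafwise homotopy equivalence, see \cite{BC85}, \cite{HS92} and \cite{Co94}. Both assertions can fail when $\Hol(\cl F)$ is not Hausdorff \cite{HLS02}. The main positive result is due to Tu \cite{Tu99b}:

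\begin{thm}[Tu]
  If $\Hol(\cl F)$ is Hausdorff and amenable, or more generally has the Haagerup property, then its assembly map is bijective for all coefficients.
\end{thm}

Tu also proved injectivity when the groupoid is Hausdorff and bolic, a coarse form of non-positive curvature along the leaves \cite{Tu99a}.

Neither hypothesis covers the Riemannian foliations, those whose holonomy preserves a transverse metric. Any finitely generated group of isometries of a closed manifold, such as an infinite group with property (T), is the holonomy of a Riemannian suspension. For Riemannian foliations, Benameur and Heitsch \cite{BH11} proved the leafwise homotopy invariance of twisted higher harmonic signatures, under a regularity assumption on the leafwise Laplacian. To our knowledge, injectivity of the assembly map has remained open for this class. We prove:

\begin{thm}\label{thm:intro-novikov}
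  If $\cl F$ is a Riemannian foliation of a closed connected manifold, then the assembly map of $\Hol(\cl F)$ is split injective for all coefficients. If the codimension is at most three, it is bijective.
\end{thm}

In \cite{BC85}, the homotopy invariance conjecture is formulated with the monodromy groupoid $\Mon(\cl F)$. For the foliation with a single leaf it is the classical Novikov conjecture, so here the group $\pi_1(M)$ has to play a role. It turns out to be the only source of difficulty.

\begin{thm}\label{thm:intro-monodromy}
  Let $\cl F$ be a Riemannian foliation of a closed connected manifold $M$. If the assembly map of $\pi_1(M)$ is injective (resp.\ bijective) for all coefficients, then so is that of $\Mon(\cl F)$.
\end{thm}

Both statements are contained in Corollary \ref{cor:main}. The geometric idea comes from Lin and Miyamoto \cite{LM23}. They use the theorems of Molino and Fedida to develop a Killing foliation near a leaf closure, and so replace its holonomy groupoid, locally, by the action groupoid of a countable group. Two things prevent a direct application to our problem. A general Riemannian foliation has no such local model, as they point out following Haefliger. Moreover, injectivity cannot be patched together by the five lemma. We therefore apply their method on the cover of $M$ that makes Molino's sheaf constant. There the lifted foliation is Killing, and the groups in the local models are abelian. This yields amenability, which does patch. The deck group of the cover is linear, and we show that its assembly map, for suitable coefficients, \emph{is} the assembly map of $\cl F$ (Theorem \ref{thm:main}). The theorem of Guentner, Higson and Weinberger on linear groups \cite{GHW05} then applies.

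Our identification of the two assembly maps follows the treatment of group extensions in \cite{CE01}, \cite{OO01} and \cite{MN06}. We do not prove surjectivity in general. Already in codimension four it would imply the Baum--Connes conjecture for certain cocompact lattices in $\Spin(3,2)$. We explain this, and compare our result to earlier ones, in Section \ref{sec:comparison}.

The method also works without a transverse metric, provided one has analyticity. We obtain split injectivity for every foliation whose holonomy preserves a real-analytic affine connection, for example an analytic Lorentzian metric (Theorem \ref{thm:analytic}).

The article is organized in the following way. Section \ref{sec:groupoids} recalls amenability and assembly maps, and Section \ref{sec:molino} recalls the theorems of Molino and Fedida. Section \ref{sec:developable} produces amenable groupoids from developable foliations. Section \ref{sec:cocycle} compares the assembly map of a groupoid with that of a group to which it maps. Section \ref{sec:main} contains the main theorem and examples, and Section \ref{sec:analytic} treats analytic connections.

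\section{Groupoids and their assembly maps}\label{sec:groupoids}

We write $s,t$ for the source and target of a groupoid $\cl G$, and set $\cl G^x:=t^{-1}(x)$. By an \define{\'etale groupoid} we mean a second-countable, locally compact, Hausdorff groupoid for which $t$ is a local homeomorphism. If $\cl G$ acts on a space $Z$, then $\cl G\ltimes Z$ is the action groupoid.

The arrows of $\Mon(\cl F)$ and of $\Hol(\cl F)$ are the leafwise paths, modulo leafwise homotopy and modulo holonomy respectively \cite{MM03}. Let $\cl G$ be one of these groupoids, and let $T$ be a complete transversal, which we take to be a countable disjoint union of open discs. If $\cl G$ is Hausdorff, its restriction $\cl G_T$ to $T$ is an \'etale groupoid Morita equivalent to $\cl G$. Amenability and the assembly map are Morita invariant, and we study them on $\cl G_T$.

\subsection{Amenability}

Our reference is \cite{AR00}.

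\begin{defn}\label{def:amenable}
  An \'etale groupoid $\cl H$ is \define{amenable} if there are non-negative functions $f_n\in C_c(\cl H)$, with $\sum_{\gamma\in\cl H^x}f_n(\gamma)\leq1$ for all $x$, such that
  \begin{equation*}
    \sum_{\gamma\in\cl H^x}f_n(\gamma)\to1\quad\text{and}\quad
    \sum_{\gamma\in\cl H^{t(\alpha)}}|f_n(\alpha^{-1}\gamma)-f_n(\gamma)|\to0,
  \end{equation*}
  uniformly for $x$ and $\alpha$ in compact sets.
\end{defn}

Action groupoids of countable amenable groups are amenable, and so are countable disjoint unions of amenable groupoids. We include proofs of two further standard properties.

\begin{lem}\label{lem:permanence}
  Let $\cl H$ be an \'etale groupoid with base $Y$. Either of the following conditions implies that $\cl H$ is amenable.
  \begin{enumeratea}
  \item There is a continuous invariant map $\rho:Y\to W$ to a compact manifold, and $W$ is covered by open sets $U$ for which $\cl H|_{\rho^{-1}(U)}$ is amenable.
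  \item For some compact Lie group $K$, the groupoid $\cl H$ acts by $K$-equivariant maps on a principal $K$-bundle $Q\to Y$, and $\cl H\ltimes Q$ is amenable.
  \end{enumeratea}
\end{lem}
\begin{proof}
  For (a), take a finite subcover $\{U_i\}$, a partition of unity $\{\varphi_i\}$ with $\operatorname{supp}\varphi_i\subseteq U_i$, and functions $f_{n,i}$ for $\cl H|_{\rho^{-1}(U_i)}$ as in Definition \ref{def:amenable}. Put $f_n:=\sum_i(\varphi_i\circ\rho\circ t)f_{n,i}$. Each $\varphi_i\circ\rho$ is invariant, so it factors out of both sums in the definition. The part of a compact set lying over $\operatorname{supp}\varphi_i$ is compact in $\cl H|_{\rho^{-1}(U_i)}$, so both limits are uniform on compact sets.

  For (b), denote by $(z,\gamma)$ the arrow of $\cl H\ltimes Q$ that lies over $\gamma$ and has target $z\in Q_{t(\gamma)}$. Given functions $f_n$ for $\cl H\ltimes Q$, set $\bar f_n(\gamma):=\int_{Q_{t(\gamma)}}f_n(z,\gamma)\,dz$, where $dz$ is the $K$-invariant probability measure. Arrows preserve these measures, so
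  \begin{equation*}
    \bar f_n(\alpha^{-1}\gamma)=\int_{Q_{t(\alpha)}}f_n\big((z,\alpha)^{-1}(z,\gamma)\big)\,dz.
  \end{equation*}
  Since $Q\to Y$ is proper, integrating the conditions on $f_n$ gives those on $\bar f_n$.
\end{proof}

\subsection{Review of the assembly map}

All $C^*$-algebras are separable, and all tensor products are maximal. For an \'etale groupoid $\cl G$, let $KK^{\cl G}$ be Le Gall's equivariant Kasparov category \cite{LG99}. It is triangulated by mapping cones. Tensor products, pullbacks along groupoid homomorphisms, and reduced crossed products are functorial for Kasparov morphisms, and they preserve exact triangles and countable direct sums.

A $\cl G$-algebra is \define{proper} if it is a $\cl G\ltimes Z$-algebra for some proper $\cl G$-space $Z$. We denote by $\cl P_{\cl G}$ the smallest triangulated subcategory that contains the proper algebras and is closed under countable direct sums. A $\cl G$-algebra is \define{weakly contractible} if its restriction to every proper open subgroupoid is zero in the Kasparov category of that subgroupoid. Properness and weak contractibility are both preserved by tensoring with any $\cl G$-algebra. The next theorem is due to Meyer and Nest for groups, and to B\"onicke and Proietti in general.

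\begin{thm}[\cite{MN06}, \cite{BP24}]\label{thm:localization}
  Let $\cl G$ be an \'etale groupoid.
  \begin{enumeratea}
  \item If $A'\in\cl P_{\cl G}$ and $A''$ is weakly contractible, then $KK^{\cl G}(A',A'')=0$.
  \item Every $\cl G$-algebra $A$ lies in an exact triangle $A'\to A\to A''$ with $A'\in\cl P_{\cl G}$ and $A''$ weakly contractible.
  \item For any such triangle, there is an isomorphism $K_*(A'\rtimes_r\cl G)\cong\Ktop_*(\cl G;A)$ under which the induced map to $K_*(A\rtimes_r\cl G)$ becomes $\mu_{\cl G,A}$.
  \item For a countable group $\Lambda$, the category $\cl P_\Lambda$ is generated by the algebras $\Ind_\Phi^\Lambda E_0$ induced from finite subgroups $\Phi\leq\Lambda$.
  \end{enumeratea}
\end{thm}

We need Tu's theorem in its strong form.

\begin{thm}[\cite{Tu99b}]\label{thm:tu}
  If $\cl H$ is an amenable \'etale groupoid with base $Y$, then $C_0(Y)$ is a retract, in $KK^{\cl H}$, of a proper $\cl H$-algebra.
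\end{thm}

Finally, we collect the facts that we use about groups.

\begin{thm}\label{thm:groups}
  Let $\Lambda$ be a countable group.
  \begin{enumeratea}
  \item If $\Lambda$ embeds coarsely in Hilbert space, its assembly map is split injective for all coefficients \cite{STY02}.
  \item If $\Lambda$ has the Haagerup property \cite{HK01} or is hyperbolic \cite{La12}, its assembly map is bijective for all coefficients.
  \item If $\Lambda\leq\GL_n(\C)$, then $\Lambda$ is exact and embeds coarsely in Hilbert space. If $n=2$, it has the Haagerup property \cite{GHW05}.
  \end{enumeratea}
\end{thm}

\section{Review of Riemannian foliations}\label{sec:molino}

Let $\cl F$ be a Riemannian foliation of codimension $q$ on a closed connected manifold $M$, and let $\pi:P\to M$ be its $O(q)$-bundle of transverse orthonormal frames. Transporting frames by holonomy defines a foliation $\cl F_P$ of $P$, whose leaves cover those of $\cl F$. We use the following parts of Molino's theory.

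\begin{thm}[{\cite[Chapters 4 and 5]{Mo88}}]\label{thm:molino}
  There is a finite-dimensional Lie algebra $\fk g$, the \define{structure algebra}, for which the following hold.
  \begin{enumeratea}
  \item The foliation $\cl F_P$ is transversely parallelizable, and so has no holonomy. Its leaf closures are the fibers of a fiber bundle $\rho:P\to W$ over a closed manifold.
  \item On each fiber $N$, it induces a $\fk g$-Lie foliation with dense leaves. Every point of $W$ has a contractible neighbourhood $U$ such that $\rho^{-1}(U)\cong N\times U$ as foliated manifolds, where $U$ is foliated by points.
  \item There is a locally constant sheaf $\mathbf C$ on $M$, the \define{Molino sheaf}, of Lie algebras of germs of transverse Killing fields. Its stalks are isomorphic to $\fk g$. Its pullback to $N$ is isomorphic to the sheaf of local transverse fields on $N$ that commute with the $\fk g$-parallelism.
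  \end{enumeratea}
\end{thm}

The foliation is called \define{Killing} when $\mathbf C$ is constant. Let $G$ be the connected and simply-connected Lie group with Lie algebra $\fk g$.

\begin{thm}[Fedida \cite{F71}]\label{thm:fedida}
  Let $\tilde N$ be the universal cover of $N$. There is a homomorphism $h:\pi_1(N)\to G$, and a locally trivial fibration $D:\tilde N\to G$ whose fibers are the lifted leaves, such that $D(\tau\cdot x)=h(\tau)D(x)$. The map $D$ takes the $\fk g$-parallelism to the left-invariant vector fields.
\end{thm}

Because $\pi_2(G)=0$, the fibers of $D$ are simply-connected. Set $\Gamma:=h(\pi_1(N))$. The map $D$ descends to the \define{Darboux cover} $\tilde N/\ker h$, whose deck group $\Gamma$ acts freely on $G$.

\begin{defn}
  The \define{Molino group} $\Lambda_{\cl F}\leq\Aut(\fk g)$ is the image of the monodromy representation of $\pi_1(M)$ on a stalk of $\mathbf C$. We write $\Lambda_{\cl F}^s$ for its image in $\Aut(\fk g/\fk r)$, where $\fk r$ is the solvable radical of $\fk g$.
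\end{defn}

Both groups are finitely generated and linear.

\begin{lem}\label{lem:monodromy}\
  \begin{enumeratea}
  \item The monodromy of $\mathbf C$ is trivial along every leafwise loop with trivial holonomy.
  \item The monodromy representation of the pullback of $\mathbf C$ to $N$ is isomorphic to $\Ad\circ h$.
  \end{enumeratea}
\end{lem}
\begin{proof}
  In a foliation chart, a transverse field is a vector field on the space of plaques. Continuing a germ of $\mathbf C$ along a leafwise path is therefore the same as pushing it forward by the holonomy of the path. This gives (a).

  A local vector field on $G$ commutes with the left-invariant fields exactly when it is locally right-invariant. So by Theorems \ref{thm:molino}(c) and \ref{thm:fedida}, the pullback of $\mathbf C$ to $\tilde N$ is the constant sheaf of right-invariant fields. A deck transformation $\tau$ covers left translation by $h(\tau)$, which acts on these fields by $\Ad(h(\tau))$. This gives (b).
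\end{proof}

\section{The groupoids of a developable foliation}\label{sec:developable}

Here we adapt the description of developable foliations in \cite[Section 5]{LM23}, so that it includes the monodromy groupoid and an auxiliary covering space.

Let $(X,\cl F_X)$ be a connected foliated manifold, and $\hat X\to X$ a Galois cover with deck group $\Delta$. Suppose that $\Delta$ acts on a manifold $Y$, and that $D:\hat X\to Y$ is an equivariant surjective submersion whose fibers are the lifted leaves. The diagonal action of $\Delta$ on $\hat X\times_Y\hat X$ is free and proper, so
\begin{equation*}
  \cl G_\Delta:=(\hat X\times_Y\hat X)/\Delta\rightrightarrows X
\end{equation*}
is a Hausdorff Lie groupoid. Sending a leafwise path to the endpoints of one of its lifts defines a homomorphism $\Mon(\cl F_X)\to\cl G_\Delta$, which is a surjective local diffeomorphism. We will meet two cases.
\begin{itemize}
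\item If the fibers of $D$ are simply-connected, this homomorphism is injective. Then $\cl G_\Delta=\Mon(\cl F_X)$.
\item If $\Delta$ acts freely on $Y$, each fiber of $D$ projects bijectively to a leaf, and the leaves have no holonomy. Then $\cl G_\Delta=\Hol(\cl F_X)$.
\end{itemize}
For any countable $\Delta$-set $S$, the groupoid $\cl G_\Delta$ acts by path lifting on the covering space $X_S:=(\hat X\times S)/\Delta$.

\begin{prop}\label{prop:developable}
  Let $j:\Delta\to\Lambda$ be a homomorphism to a countable group, with amenable kernel. Let $\Phi\leq\Lambda$ be finite, and let $\Delta$ act on $S:=\Lambda/\Phi$ through $j$. Then $\cl G_\Delta\ltimes X_S$ is Morita equivalent to an amenable \'etale groupoid.
\end{prop}
\begin{proof}
  Consider the two surjective submersions
  \begin{equation*}
    \begin{tikzcd}
      & \hat X\times S \ar[dl] \ar[dr,"D\times\mathrm{id}"] & \\
      X_S & & Y\times S.
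    \end{tikzcd}
  \end{equation*}
  Pull back $\cl G_\Delta\ltimes X_S$ along the left one, and $\Delta\ltimes(Y\times S)$ along the right one. In both pullbacks, an arrow from $(x,a)$ to $(x',a')$ is an element $\delta\in\Delta$ with $\delta\cdot D(x)=D(x')$ and $\delta\cdot a=a'$, and composition is multiplication in $\Delta$. The pullbacks are thus isomorphic, and the two groupoids are Morita equivalent.

  Now choose a point $a$ in each $\Delta$-orbit of $S$. Then $\Delta\ltimes(Y\times S)$ is Morita equivalent to the disjoint union of the groupoids $\Delta_a\ltimes Y$. The stabilizer $\Delta_a$ is the preimage under $j$ of a conjugate of $\Phi$. It contains $\ker j$ with finite index, and is therefore amenable.
\end{proof}

\section{The assembly map of a groupoid with a cocycle}\label{sec:cocycle}

Let $\cl G$ be an \'etale groupoid with base $T$, and let $\Lambda$ be a countable group. A \define{cocycle} is a continuous homomorphism $c:\cl G\to\Lambda$. For each subgroup $\Phi\leq\Lambda$, it gives an action of $\cl G$ on $T\times\Lambda/\Phi$, namely
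\begin{equation}\label{eq:action}
  \gamma\cdot(s(\gamma),\lambda\Phi):=(t(\gamma),c(\gamma)\lambda\Phi).
\end{equation}

\begin{defn}
  The cocycle $c$ is \define{admissible} if $\cl G\ltimes(T\times\Lambda/\Phi)$ is amenable for every finite subgroup $\Phi\leq\Lambda$.
\end{defn}

Fix an admissible cocycle. Given a $\cl G$-algebra $A$ and a $\Lambda$-algebra $E$, we regard $A\otimes E$ as a $\cl G$-algebra, with $\cl G$ acting on $E$ through $c$. Taking for $E$ the algebra $C_0(\Lambda)$ with left translations, we define
\begin{equation*}
  B(A):=(A\otimes C_0(\Lambda))\rtimes_r\cl G.
\end{equation*}
Right translations make $B(A)$ a $\Lambda$-algebra.

\begin{lem}\label{lem:duality}\
  \begin{enumeratea}
  \item There is an isomorphism, natural in $E$,
    \begin{equation*}
      K_*\big((A\otimes E)\rtimes_r\cl G\big)\cong K_*\big((B(A)\otimes E)\rtimes_r\Lambda\big).
    \end{equation*}
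  \item If $A$ is a proper $\cl G$-algebra, then $B(A)$ is a proper $\Lambda$-algebra.
  \end{enumeratea}
\end{lem}
\begin{proof}
  Reduced crossed products by commuting actions may be taken in either order. The crossed product of $C_0(\Lambda)$ by right translations is the algebra $\cl K$ of compact operators on $\ell^2(\Lambda)$. The action of $\cl G$ on $\cl K$ is implemented by the left regular representation composed with $c$, so it can be untwisted. Thus
  \begin{equation}\label{eq:takai}
    B(A)\rtimes_r\Lambda\cong(A\otimes\cl K)\rtimes_r\cl G\cong(A\rtimes_r\cl G)\otimes\cl K.
  \end{equation}

  Next, consider the automorphism of $C_0(\Lambda,E)$ that sends $f$ to $\lambda\mapsto\lambda^{-1}\cdot f(\lambda)$. It converts the diagonal left action into left translation alone, and it converts right translation into the diagonal right action. The crossed products defining $B(A)$ and $B(A\otimes E)$ are crossed products by the amenable groupoid $\cl G\ltimes(T\times\Lambda)$. They therefore agree with the full crossed products \cite[Section 6.1]{AR00}, which commute with tensoring by an algebra with trivial action. We conclude that $B(A\otimes E)\cong B(A)\otimes E$ as $\Lambda$-algebras.

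  Applying \eqref{eq:takai} to $A\otimes E$ now gives the isomorphism in (a). It is natural for equivariant $*$-homomorphisms in $E$. It is then natural on $KK^\Lambda$, since every morphism there is a composite of $*$-homomorphisms and of inverses of those that are $KK^\Lambda$-equivalences \cite{Me00}.

  For (b), let $A$ be a $\cl G\ltimes Z$-algebra with $Z$ proper. The $\cl G$-space $Z\times\Lambda$ is also proper, so its orbit space $Z'$ is locally compact and Hausdorff. The algebra $C_0(Z')$ acts on $B(A)$ by central multipliers, non-degenerately and $\Lambda$-equivariantly. We must see that $\Lambda$ acts properly on $Z'$.

  Any compact subset of $Z'$ lies in the image of a set $C\times\Sigma$, with $C$ compact and $\Sigma$ finite. Suppose that this image meets its translate by $\lambda$. Then $\lambda\in\Sigma^{-1}c(\gamma)\Sigma$ for some arrow $\gamma$ taking a point of $C$ into $C$. These arrows form a compact set, on which $c$ takes finitely many values. Hence there are only finitely many such $\lambda$.
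\end{proof}

\begin{prop}\label{prop:assembly}
  If $c:\cl G\to\Lambda$ is admissible, then for every $\cl G$-algebra $A$ there is a commutative diagram
  \begin{equation*}
    \begin{tikzcd}[column sep=large]
      \Ktop_*(\cl G;A) \ar[r,"\mu_{\cl G,A}"] \ar[d,"\cong"'] & K_*(A\rtimes_r\cl G) \ar[d,"\cong"] \\
      \Ktop_*(\Lambda;B(A)) \ar[r,"\mu_{\Lambda,B(A)}"] & K_*(B(A)\rtimes_r\Lambda).
    \end{tikzcd}
  \end{equation*}
\end{prop}
\begin{proof}
  Define a functor on $KK^{\cl G}\times KK^\Lambda$ by
  \begin{equation*}
    F(A,E):=K_*\big((A\otimes E)\rtimes_r\cl G\big).
  \end{equation*}
  In each variable, $F$ takes exact triangles to long exact sequences and preserves countable direct sums. We show that it vanishes in two situations.

  First, $F(A,E)=0$ if $A\in\cl P_{\cl G}$ and $E$ is weakly contractible. It is enough to treat proper $A$. In that case $B(A)\otimes E$ is proper by Lemma \ref{lem:duality}(b), and it is weakly contractible because $E$ is. By Theorem \ref{thm:localization}(a), it is zero in $KK^\Lambda$. Lemma \ref{lem:duality}(a) gives the claim.

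  Second, $F(A,E)=0$ if $A$ is weakly contractible and $E\in\cl P_\Lambda$. By Theorem \ref{thm:localization}(d), it is enough to treat $E=\Ind_\Phi^\Lambda E_0$ with $\Phi$ finite. Such an $E$ is fibered equivariantly over $\Lambda/\Phi$, so $A\otimes E$ is an algebra for the amenable groupoid $\cl H:=\cl G\ltimes(T\times\Lambda/\Phi)$. Tensor the retraction of Theorem \ref{thm:tu} with $A\otimes E$ over the base of $\cl H$. This exhibits $A\otimes E$ as a retract of a proper $\cl H$-algebra $Q$, in $KK^{\cl H}$ and hence in $KK^{\cl G}$. For any $\cl H$-space $Z$ we have $\cl H\ltimes Z=\cl G\ltimes Z$, so $Q$ is also a proper $\cl G$-algebra. But $A\otimes E$ is weakly contractible, so $KK^{\cl G}(Q,A\otimes E)=0$. Therefore $A\otimes E$ is zero in $KK^{\cl G}$, and the claim follows.

  Now choose triangles $A'\to A\to A''$ in $KK^{\cl G}$ and $E'\to\C\to E''$ in $KK^\Lambda$ as in Theorem \ref{thm:localization}(b). They give a commutative square
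  \begin{equation*}
    \begin{tikzcd}
      F(A',E') \ar[r] \ar[d] & F(A',\C) \ar[d] \\
      F(A,E') \ar[r] & F(A,\C).
    \end{tikzcd}
  \end{equation*}
  The top arrow is an isomorphism since $F(A',E'')=0$, and the left arrow is an isomorphism since $F(A'',E')=0$. By Theorem \ref{thm:localization}(c), the right arrow is $\mu_{\cl G,A}$. The triangle
  \begin{equation*}
    B(A)\otimes E'\to B(A)\to B(A)\otimes E''
  \end{equation*}
  is again of the type in Theorem \ref{thm:localization}(b). So by Lemma \ref{lem:duality}(a), the bottom arrow is $\mu_{\Lambda,B(A)}$.
\end{proof}

\section{The assembly map of a Riemannian foliation}\label{sec:main}

We begin by turning covering spaces into cocycles. Let $(M,\cl F)$ be a connected foliated manifold with complete transversal $T$. Let $\Lambda$ be a quotient of $\pi_1(M)$, and $\hat M\to M$ the corresponding Galois cover, with $\Lambda$ acting on the right. As $T$ is a disjoint union of discs, it has a lift $\sigma:T\to\hat M$. Given a leafwise path $\gamma$ from $x\in T$ to $y\in T$, its lift starting at $\sigma(x)$ ends at $\sigma(y)\cdot c(\gamma)$ for a unique $c(\gamma)\in\Lambda$. This defines a cocycle $c$ on $\Mon(\cl F)_T$.

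If leafwise loops with trivial holonomy lift to loops, then $c$ descends to $\Hol(\cl F)_T$. In either case, $\sigma$ identifies the part of $\hat M/\Phi$ lying over $T$ with $T\times\Lambda/\Phi$, and it identifies path lifting with the action \eqref{eq:action}.

Here is our main result.

\begin{thm}\label{thm:main}
  Let $\cl F$ be a Riemannian foliation of a closed connected manifold $M$, and let $(\cl G,\Lambda)$ be one of the pairs
  \begin{equation*}
    (\Hol(\cl F),\Lambda_{\cl F}),\qquad(\Hol(\cl F),\Lambda^s_{\cl F}),\qquad(\Mon(\cl F),\pi_1(M)).
  \end{equation*}
  Then every assembly map of $\cl G$ is isomorphic to an assembly map of $\Lambda$.

  More precisely, $\cl G$ is Hausdorff, the cocycle $c:\cl G_T\to\Lambda$ is defined and admissible, and $\mu_{\cl G_T,A}$ is isomorphic to $\mu_{\Lambda,B(A)}$ for every $\cl G_T$-algebra $A$.
\end{thm}

We first derive the statements announced in the introduction.

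\begin{cor}\label{cor:main}
  In the setting of Theorem \ref{thm:main}, the following hold.
  \begin{enumeratea}
  \item The assembly map of $\Hol(\cl F)$ is split injective for all coefficients, and the algebra $C^*_r(\Hol(\cl F))$ is exact.
  \item This map is bijective for all coefficients if every simple factor of $(\fk g/\fk r)\otimes\C$ is isomorphic to $\fk{sl}_2(\C)$. That is the case when $\dim\fk g/\fk r\leq7$, and in particular in codimension $q\leq3$.
  \item If the assembly map of $\pi_1(M)$ is injective (resp.\ bijective) for all coefficients, so is that of $\Mon(\cl F)$. Injectivity thus holds if $\pi_1(M)$ embeds coarsely in Hilbert space, and bijectivity holds if $\pi_1(M)$ is hyperbolic or has the Haagerup property.
  \end{enumeratea}
\end{cor}
\begin{proof}
  The group $\Lambda_{\cl F}$ is linear. So part (c) and the injectivity in (a) follow from Theorems \ref{thm:main} and \ref{thm:groups}. The algebra $B(C_0(T))$ is the $C^*$-algebra of an amenable groupoid, and hence nuclear. Its reduced crossed product by the exact group $\Lambda_{\cl F}$ is exact, and by \eqref{eq:takai} it is stably isomorphic to $C^*_r(\Hol(\cl F))$. This completes (a).

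  Under the hypothesis of (b), a finite-index subgroup of $\Lambda^s_{\cl F}$ embeds in a finite product of countable subgroups of $\mathrm{SL}_2(\C)/\{\pm1\}$. The Haagerup property passes to quotients by finite normal subgroups, finite products, subgroups, and finite-index overgroups. So $\Lambda^s_{\cl F}$ has this property by Theorem \ref{thm:groups}(c), and Theorem \ref{thm:groups}(b) gives bijectivity.

  Finally, a complex simple Lie algebra other than $\fk{sl}_2(\C)$ has dimension at least $8$. By Theorem \ref{thm:molino}(c), $\fk g$ is an algebra of germs of Killing fields on a $q$-manifold. Thus $\dim\fk g\leq q(q+1)/2$, which is at most $6$ when $q\leq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  For the first two pairs, $c$ descends to the holonomy groupoid by Lemma \ref{lem:monodromy}(a). By Proposition \ref{prop:assembly}, it remains to show that $\cl G$ is Hausdorff and that $c$ is admissible.

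  The groupoid $\cl G$ acts on the frame bundle $P$ by linear holonomy. Set $\cl G_P:=\cl G\ltimes P$. If $\cl G=\Mon(\cl F)$, then $\cl G_P=\Mon(\cl F_P)$, because the leaves of $\cl F_P$ cover those of $\cl F$. If $\cl G=\Hol(\cl F)$, then $\cl G_P=\Hol(\cl F_P)$. Indeed, $\cl F_P$ has no holonomy, and a germ of an isometry that fixes a frame is the identity.

  Fix a saturated open set $X:=\rho^{-1}(U)\cong N\times U$ as in Theorem \ref{thm:molino}(b). By Theorem \ref{thm:fedida}, it develops onto $Y:=G\times U$. If $\cl G$ is the monodromy groupoid, we develop on $\tilde N\times U$, with deck group $\Delta:=\pi_1(N)$. If $\cl G$ is the holonomy groupoid, we develop on $(\tilde N/\ker h)\times U$, with deck group $\Delta:=\Gamma$. These are the two cases of Section \ref{sec:developable}, so in both
  \begin{equation}\label{eq:local-model}
    \cl G_P|_X=\cl G_\Delta.
  \end{equation}
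  Two arrows of $\cl G_P$ with different sources can be separated by open sets. Two arrows with the same source lie in one of the open Hausdorff subgroupoids \eqref{eq:local-model}. So $\cl G_P$ is Hausdorff, and hence so is its quotient $\cl G$ by the compact group $O(q)$.

  We claim that the composite $\pi_1(N)\to\pi_1(P)\to\pi_1(M)\to\Lambda$ induces a homomorphism $j:\Delta\to\Lambda$ with solvable kernel. We take the three pairs in turn.
  \begin{itemize}
  \item Let $\Lambda=\Lambda_{\cl F}$. By Lemma \ref{lem:monodromy}(b), the composite is $\Ad\circ h$. It factors through $\Gamma$, and $\ker j$ lies in the center of $G$.
  \item Let $\Lambda=\Lambda^s_{\cl F}$. The composite factors through $\Gamma$ for the same reason. Let $R$ be the radical of $G$. An element of $\ker j$ acts trivially on $\fk g/\fk r$, so its image in $G/R$ is central. The commutator subgroup of $\ker j$ therefore lies in the solvable group $R$.
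  \item Let $\Lambda=\pi_1(M)$. By the homotopy sequences of $\rho$ and $\pi$, the kernel of $\pi_1(N)\to\pi_1(P)$ is a quotient of $\pi_2(W)$, and the kernel of $\pi_1(P)\to\pi_1(M)$ is a quotient of $\pi_1(O(q))$. Both are abelian, so $\ker j$ is metabelian.
  \end{itemize}

  Now fix a finite subgroup $\Phi\leq\Lambda$, and put $S:=\Lambda/\Phi$. The pullback of the covering space $\hat M/\Phi$ to $X$ is $X_S$, where $\Delta$ acts on $S$ through $j$. The manifold $P_T:=\pi^{-1}(T)$ is a complete transversal to $\cl F_P$. Consider the \'etale groupoid
  \begin{equation*}
    \cl H':=\cl G_T\ltimes(P_T\times S).
  \end{equation*}
  The map $\rho$ induces a continuous invariant map from its base to $W$. By \eqref{eq:local-model}, the part of $\cl H'$ lying over $U$ is the restriction of $\cl G_\Delta\ltimes X_S$ to a complete transversal. It is amenable by Proposition \ref{prop:developable} and the claim. Lemma \ref{lem:permanence}(a) shows that $\cl H'$ is amenable.

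  Finally, $\cl H'$ is the action groupoid of $\cl G_T\ltimes(T\times S)$ on the principal $O(q)$-bundle $P_T\times S$. By Lemma \ref{lem:permanence}(b), the groupoid $\cl G_T\ltimes(T\times S)$ is amenable. Thus $c$ is admissible.
\end{proof}

\begin{ex}\label{ex:killing}
  Suppose that $\cl F$ is Killing, or more generally that $\fk g$ is solvable. Then $\Lambda^s_{\cl F}$ is trivial, and admissibility says that $\Hol(\cl F)$ is amenable. Here we recover a known fact, cf.\ \cite{Ca88}.
\end{ex}

\begin{ex}\label{ex:non-developable}
  Fix $n\geq3$ and an irrational number $a$, and foliate the unit sphere $S^{2n+1}\subseteq\C^n\times\C$ by the orbits of $(z,w)\mapsto(e^{i\theta}z,e^{ia\theta}w)$. Let $\Gamma_0\leq\mathrm{SU}(n)$ be any finitely generated subgroup, for instance a dense subgroup with property (T). Take a closed manifold $X_0$ and a surjection $\pi_1(X_0)\to\Gamma_0$. The products of $\tilde X_0$ with the orbits define a Riemannian foliation of
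  \begin{equation*}
    M:=(\tilde X_0\times S^{2n+1})/\pi_1(X_0).
  \end{equation*}
  Its lift to the universal cover has leaves that are not closed, so it is not developable. Corollary \ref{cor:main}(a) applies whatever the choice of $\Gamma_0$.
\end{ex}

\subsection{Comparison to earlier results}\label{sec:comparison}

For a Lie foliation, Fedida's theorem makes the holonomy groupoid Morita equivalent to $\Gamma\ltimes G$. Injectivity is then a direct consequence of \cite{GHW05}, and the same is true for isometric suspensions. These are developable foliations, where a single group action describes the whole groupoid. Theorem \ref{thm:main} removes the need for such a description. The non-developable part of the foliation, like the weighted flow in Example \ref{ex:non-developable}, is absorbed into the coefficient algebra. Unlike \cite{Tu99a} and \cite{BH11}, we assume nothing about the geometry or the spectrum of the leaves.

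The local models of \cite{LM23} are affine actions transverse to the Killing foliation itself. For amenability, the simpler models $\Delta\ltimes(G\times U)$ on the frame bundle are enough, since one can average over frames. This is why we do not need the completeness assumption that \cite{LM23} places on the transverse action.

\begin{rem}
  The bound $q\leq3$ cannot be raised without progress on groups. The quadratic form $x_1^2+x_2^2+x_3^2-\sqrt2(x_4^2+x_5^2)$ yields a torsion-free cocompact lattice $\Gamma_0\leq\Spin(3,2)$, which Galois conjugation embeds in $\Spin(5)$. Suspending its action on $S^4$ gives a Riemannian foliation of codimension four, whose holonomy groupoid is Morita equivalent to $\Gamma_0\ltimes S^4$.

  The Dirac operator of $S^4$, twisted by a half-spinor bundle, has equivariant index $\pm1$. So $\C$ is a retract of $C(S^4)$ in $KK^{\Gamma_0}$. Surjectivity for this foliation would thus give the Baum--Connes conjecture for $\Gamma_0$, which as far as we know is open.
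\end{rem}

\section{Foliations with an analytic transverse connection}\label{sec:analytic}

In this section, $M$ is connected but need not be compact. We assume that the transversal $T$ carries a real-analytic structure and an analytic affine connection $\nabla$, both preserved by holonomy. Holonomy transformations are then analytic, so $\Hol(\cl F)$ is Hausdorff.

The germs of infinitesimal affine transformations of $\nabla$ form a locally constant sheaf of finite-dimensional Lie algebras, see \cite{No60} and \cite{Am79}. Being holonomy invariant, it induces a locally constant sheaf on $M$, which takes the place of Molino's. Let $\Lambda$ be its monodromy group, a countable linear group. The proof of Lemma \ref{lem:monodromy}(a) shows that we obtain a cocycle $c:\Hol(\cl F)_T\to\Lambda$.

\begin{thm}\label{thm:analytic}
  The cocycle $c$ is admissible. Consequently, the assembly map of $\Hol(\cl F)$ is split injective for all coefficients.
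\end{thm}

The proof follows the idea of Gromov's centralizer theorem \cite{Gr88}, which is to add the infinitesimal symmetries to the geometric structure. We use three facts from \cite[Sections 3.3 and 5.3]{AR00}.
\begin{itemize}
\item An \'etale groupoid is amenable if and only if it is measurewise amenable.
\item Measurewise amenability can be checked on each fiber of an invariant Borel map to a standard Borel space.
\item It holds when the isotropy groups are amenable and the orbit relation is measurewise amenable.
\end{itemize}

\begin{proof}
  The second statement follows from the first, by Proposition \ref{prop:assembly} and Theorem \ref{thm:groups}. Put $\hat T:=T\times\Lambda$ and $\cl H:=\Hol(\cl F)_T\ltimes\hat T$. For finite $\Phi$, the map $\hat T\to T\times\Lambda/\Phi$ is a principal $\Phi$-bundle. By Lemma \ref{lem:permanence}(b), it therefore suffices to show that $\cl H$ is amenable.

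  The sheaf is constant on the cover $\hat M$. Hence there are $\cl H$-invariant analytic vector fields $X_1,\ldots,X_d$ on $\hat T$ whose germs, at every point, form a basis of the infinitesimal affine transformations. Let $\fk z$ be the center of the Lie algebra that they span. Call a local diffeomorphism of $\hat T$ a \define{symmetry} if it preserves $\nabla$ and every $X_i$. The arrows of $\cl H$ are germs of symmetries, and the germs of infinitesimal symmetries are exactly the germs of elements of $\fk z$.

  Let $Q$ be the bundle of all linear frames of $\hat T$. For $z\in Q$, let $\kappa_k(z)$ be the list of components, in the frame $z$, of the torsion, the curvature, the $X_i$, and their covariant derivatives up to order $k$. This is a $\GL_q(\R)$-equivariant map from $Q$ to a tensor representation $V_k$. Write $\kappa:=(\kappa_k)_{k\geq0}$, and let $e_z$ denote the normal coordinate parametrization defined by $z$. By analyticity, $\kappa(z)=\kappa(z')$ if and only if $e_{z'}\circ e_z^{-1}$ is a symmetry. For $\nabla$ this is \cite[Chapter VI, Theorem 7.2]{KN63}, and for the $X_i$ it holds because their Taylor series agree.

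  We claim that near $z$, the fiber of $\kappa$ through $z$ is the local orbit of the natural lift of $\fk z$ to $Q$. The orbit certainly lies in the fiber. If the claim fails, then after flowing along $\fk z$ we find frames $z_n\neq z$ in the fiber that converge to $z$ inside a slice transverse to the orbit. Passing to a subsequence, they approach $z$ in a direction $v\neq0$ tangent to the slice. The maps $e_{z'}\circ e_z^{-1}$ depend smoothly on $z'$, on a fixed connected domain, and are symmetries for $z'=z_n$. Their derivative in the direction $v$ is therefore an infinitesimal symmetry, whose lift has the value $v$ at $z$. Then $v$ is tangent to the $\fk z$-orbit, a contradiction. By second countability, each fiber of $\kappa$ is a countable union of local $\fk z$-orbits.

  Real algebraic actions have locally closed orbits, so each $V_k/\GL_q(\R)$ is a standard Borel space. The map $\kappa$ induces an $\cl H$-invariant Borel map
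  \begin{equation*}
    \hat T\to\prod_kV_k/\GL_q(\R).
  \end{equation*}
  Let $O$ be one of its non-empty fibers. For frames $z,z'$ over points of $O$, the sets $\{g\mid\kappa_k(zg)=\kappa_k(z')\}$ form a decreasing sequence of non-empty algebraic sets, so they have a common point. Thus $O$ is the projection of a single fiber of $\kappa$, and any two of its points are related by a symmetry. It remains to examine the isotropy groups and the orbit relation of $\cl H|_O$.

  The isotropy group at $x\in O$ embeds, by differentiation, in the stabilizer of $\kappa(z)$ in $\GL_q(\R)$, where $z$ is a frame at $x$. This stabilizer is algebraic, so it has finitely many components. It acts by germs of symmetries fixing $x$, so its Lie algebra embeds in $\fk z$ and is abelian. The isotropy group is therefore virtually abelian.

  Symmetries preserve each element of $\fk z$, so the subspace $\fk z_0$ of elements vanishing at $x$ is the same for all $x\in O$. Cover $O$ by countably many local orbits $O_i$, each parametrized injectively, using the flows of $\fk z$, by a ball in $\fk z/\fk z_0$. Cover $\cl H$ by countably many open bisections. A bisection commutes with the flows. In the parameters of $O_i$ and $O_j$, it is therefore defined on an open set and is locally a translation.

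  Only countably many translations arise in this way, and they generate a countable subgroup $\Theta\leq\fk z/\fk z_0$. Assign to each point of $O$ the first $O_i$ containing it, together with its parameter there. This is a Borel injection $O\to\N\times\fk z/\fk z_0$. It takes the orbit relation of $\cl H|_O$ into the product of the full relation on $\N$ with the orbit relation of the abelian group $\Theta$. The product is measurewise amenable, and so are its Borel subrelations. Hence $\cl H$ is amenable.
\end{proof}

\begin{thebibliography}{GHW05}

\bibitem[Am79]{Am79} A.~M. Amores, \emph{Vector fields of a finite type $G$-structure}, J. Differential Geom. \textbf{14} (1979), 1--6.

\bibitem[AR00]{AR00} C.~Anantharaman-Delaroche and J.~Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem[BC85]{BC85} P.~Baum and A.~Connes, \emph{Leafwise homotopy equivalence and rational Pontrjagin classes}, Foliations (Tokyo, 1983), Adv. Stud. Pure Math. 5, 1985, 1--14.

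\bibitem[BC00]{BC00} P.~Baum and A.~Connes, \emph{Geometric $K$-theory for Lie groups and foliations}, Enseign. Math. \textbf{46} (2000), 3--42; first circulated in 1982.

\bibitem[BH11]{BH11} M.-T. Benameur and J.~L. Heitsch, \emph{The twisted higher harmonic signature for foliations}, J. Differential Geom. \textbf{87} (2011), 389--467.

\bibitem[BP24]{BP24} C.~B\"onicke and V.~Proietti, \emph{Categorical approach to the Baum--Connes conjecture for \'etale groupoids}, J. Inst. Math. Jussieu \textbf{23} (2024), 2319--2364.

\bibitem[Ca88]{Ca88} Y.~Carri\`ere, \emph{Feuilletages riemanniens \`a croissance polyn\^omiale}, Comment. Math. Helv. \textbf{63} (1988), 1--20.

\bibitem[CE01]{CE01} J.~Chabert and S.~Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. \textbf{6} (2001), 127--183.

\bibitem[Co94]{Co94} A.~Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

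\bibitem[F71]{F71} E.~Fedida, \emph{Sur les feuilletages de Lie}, C. R. Acad. Sci. Paris \textbf{272} (1971), 999--1001.

\bibitem[Gr88]{Gr88} M.~Gromov, \emph{Rigid transformations groups}, G\'eom\'etrie diff\'erentielle (Paris, 1986), Travaux en Cours 33, Hermann, 1988, 65--139.

\bibitem[GHW05]{GHW05} E.~Guentner, N.~Higson, and S.~Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{101} (2005), 243--268.

\bibitem[HK01]{HK01} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001), 23--74.

\bibitem[HLS02]{HLS02} N.~Higson, V.~Lafforgue, and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem[HS92]{HS92} M.~Hilsum and G.~Skandalis, \emph{Invariance par homotopie de la signature \`a coefficients dans un fibr\'e presque plat}, J. Reine Angew. Math. \textbf{423} (1992), 73--99.

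\bibitem[KN63]{KN63} S.~Kobayashi and K.~Nomizu, \emph{Foundations of differential geometry, I}, Interscience, 1963.

\bibitem[La12]{La12} V.~Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. \textbf{6} (2012), 1--197.

\bibitem[LG99]{LG99} P.-Y. Le~Gall, \emph{Th\'eorie de Kasparov \'equivariante et groupo\"{\i}des, I}, $K$-Theory \textbf{16} (1999), 361--390.

\bibitem[LM23]{LM23} Y.~Lin and D.~Miyamoto, \emph{Riemannian foliations and quasifolds}, arXiv preprint, September 2023.

\bibitem[Me00]{Me00} R.~Meyer, \emph{Equivariant Kasparov theory and generalized homomorphisms}, $K$-Theory \textbf{21} (2000), 201--228.

\bibitem[MN06]{MN06} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

\bibitem[MM03]{MM03} I.~Moerdijk and J.~Mr\v{c}un, \emph{Introduction to foliations and Lie groupoids}, Cambridge University Press, 2003.

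\bibitem[Mo88]{Mo88} P.~Molino, \emph{Riemannian foliations}, Progr. Math. 73, Birkh\"auser, 1988.

\bibitem[No60]{No60} K.~Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960), 105--120.

\bibitem[OO01]{OO01} H.~Oyono-Oyono, \emph{Baum--Connes conjecture and extensions}, J. Reine Angew. Math. \textbf{532} (2001), 133--149.

\bibitem[STY02]{STY02} G.~Skandalis, J.-L. Tu, and G.~Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology \textbf{41} (2002), 807--834.

\bibitem[Tu99a]{Tu99a} J.-L. Tu, \emph{La conjecture de Novikov pour les feuilletages hyperboliques}, $K$-Theory \textbf{16} (1999), 129--184.

\bibitem[Tu99b]{Tu99b} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory \textbf{17} (1999), 215--264.

\end{thebibliography}

\end{document}
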